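\documentclass[11pt]{report}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\one}{\mathbf{1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vntimes}{\mathbin{\overline{\otimes}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sl}{Sl}

\title{Pure-State Trajectories for\\ Completely Positive Semigroups}
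\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every continuous semigroup of normal unital completely positive
maps on $B(H)$, with $H$ separable, is the average of a classical Markov
process of pure states. The process is Feller, is produced by a continuous
measurement that does not depend on the initial state, and respects every
unitary symmetry of the semigroup. Nothing is assumed about the generator, so
the theorem covers semigroups with no Lindblad form, including
E$_0$-semigroups of type III.

We deduce that every Arveson product system is a subsystem of a classical one,
meaning one with a factorizing family of maximal abelian subalgebras. We also
show that the passage to a larger system cannot be avoided. There is a product
system with no such family, and it therefore does not arise from any continuous
product of measure classes.
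\end{abstract}

\chapter*{Preface: Conventions and Prerequisites}

We assume the basic theory of von Neumann algebras, including direct integrals
(\cite{Dixmier}, Part II), and of weak convergence of probability measures on
Polish spaces. Brownian excursions enter only in the last chapter, and the facts
needed about them are stated there.

Hilbert spaces are complex and separable, and inner products are linear on the
right. A \textbf{channel} on $B(H)$ is a normal unital completely positive map
$\psi: B(H)\to B(H)$. By Kraus's theorem it has the form
$\psi(a)=\sum_i v_i^*av_i$ for countably many $v_i\in B(H)$. We write $\psi_*$
for its preadjoint on the trace class, and also for the amplification
$\psi_*\otimes\id$.

For a Hilbert space $K$, let $\PP(K)$ be the set of rank-one projections on $K$,
that is, the pure normal states of $B(K)$. The projection onto a nonzero vector
$x$ is written $[x]$. The formula
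\[
\dist([x],[y])=\min_{|c|=1}\|x-cy\|, \qquad \|x\|=\|y\|=1,
\]
defines a bounded complete metric, which induces the trace-norm topology. The
\textbf{barycenter} of a probability measure $\nu$ on $\PP(K)$ is the density
operator $\int p\,d\nu(p)$.

\chapter{Introduction to Unravellings}

\section{Semigroups, Instruments, and Unravellings}

\begin{definition}
A \textbf{CP$_0$-semigroup} on $B(H)$ is a family $\phi=\{\phi_t\}_{t\ge0}$ of
channels such that $\phi_0=\id$, $\phi_s\circ\phi_t=\phi_{s+t}$, and
$t\mapsto\phi_t(a)$ is ultraweakly continuous for each $a$. It is an
\textbf{E$_0$-semigroup} if each $\phi_t$ is multiplicative.
\end{definition}

The semigroup $\{\phi_{t*}\}$ is weakly continuous, hence strongly continuous.
Its amplifications are strongly continuous too, as one checks on elementary
tensors.

Let $\XX=H\otimes\ell^2$, which we identify with the Hilbert--Schmidt operators
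from $\ell^2$ to $H$, and let $\PP=\PP(\XX)$. The factor $\ell^2$ is a spectator
with which the system may be entangled. We regard $\PP(H)$ as the subset
$\PP(H\otimes e_1)$ of $\PP$.

\begin{definition}
An \textbf{instrument} on $H$ is a standard probability space $(\Omega,\mu)$
together with an isometry
\[
W: H\to L^2(\Omega,\mu;H)=L^2(\Omega,\mu)\otimes H .
\]
We write $W$ also for the amplification $\XX\to L^2(\Omega,\mu;\XX)$.
\begin{enumerate}
\item The \textbf{channel} of $W$ is $a\mapsto W^*(\one\otimes a)W$.
\item The \textbf{kernel} of $W$ is the Markov kernel $P_W$ on $\PP$ given by
\[
(P_Wf)([x])=\int_\Omega \|Wx(\omega)\|^2\, f([Wx(\omega)])\,d\mu(\omega),
\qquad \|x\|=1 .
\]
\item The \textbf{composite} of $W$ with an instrument $W'$ on $(\Omega',\mu')$
is the instrument $W*W'=(\one\otimes W')W$ on
$(\Omega\times\Omega',\mu\times\mu')$.
\end{enumerate}
\end{definition}

\begin{remark}
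An instrument describes a measurement which loses no information. In the state
$[x]$ the outcome $\omega$ has law $\|Wx\|^2\mu$, and the system is left in the
pure state $[Wx(\omega)]$. The measure $\mu$ is only a reference: one may
rescale $W$ by a function of $\omega$ and change $\mu$ to compensate, without
changing $P_W$.
\end{remark}

The following facts are immediate from the definitions. We have $W(xb)=(Wx)b$
for $b\in B(\ell^2)$, and $W(x\eta)=(Wx)\eta$ for $\eta\in\ell^2$. The kernel
$P_W$ restricts to a kernel on $\PP(H)$. If $W$ and $W'$ have channels $\psi$
and $\psi'$, then $W*W'$ has channel $\psi\circ\psi'$, and
\begin{equation}\label{eqbasic}
P_{W*W'}=P_WP_{W'},\qquad\qquad \int_\PP q\,P_W(p,dq)=\psi_*(p).
\end{equation}

\begin{definition}\label{defunravel}
An \textbf{unravelling} of a CP$_0$-semigroup $\phi$ is a family of instruments
$\{W_t\}_{t\ge0}$, with kernels $P_t=P_{W_t}$, such that
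\begin{enumerate}
\item $W_t$ has channel $\phi_t$,
\item $P_0$ is the identity and $P_sP_t=P_{s+t}$, and
\item the map $(t,p)\mapsto P_t(p,\cdot)$ is weakly continuous.
\end{enumerate}
\end{definition}

\section{Product Systems and Diagonals}

A \textbf{product system} is a Borel field $E=\{E_t\}_{t>0}$ of nonzero Hilbert
spaces of constant dimension, with an associative Borel multiplication that
induces unitaries $E_s\otimes E_t\to E_{s+t}$. The dimension is then $1$ or
$\infty$. The product system of an E$_0$-semigroup $\alpha$ on $B(H)$ is
\[
E_t=\{T\in B(H): \alpha_t(a)T=Ta \text{ for all } a\in B(H)\},
\qquad S^*T=\la S,T\ra\one,
\]
with multiplication of operators. Any orthonormal basis $\{T_i\}$ of $E_t$
satisfies $\sum_iT_iT_i^*=\one$. We use \textbf{Arveson's theorem} that every
product system is isomorphic to the product system of some E$_0$-semigroup
(\cite{ArvesonIV}; see also \cite{ArvesonBook}).

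A \textbf{unit} is a nonzero Borel section with $u_su_t=u_{s+t}$. A system with
no unit is of \textbf{type III}.

\begin{definition}
A \textbf{diagonal} of a product system $E$ is a family of maximal abelian von
Neumann algebras $\DD_t\subset B(E_t)$ such that the multiplication carries
$\DD_s\vntimes\DD_t$ onto $\DD_{s+t}$. We call $E$ \textbf{classical} if it has
a diagonal.
\end{definition}

\section{Motivation and Examples}

\begin{example}\label{exlindblad}
Suppose $\phi$ has the Lindblad generator
$a\mapsto\sum_{i=1}^mL_i^*aL_i+K^*a+aK$, with bounded coefficients. Let $V_t$
solve the linear stochastic Schr\"odinger equation
\[
dV_t=KV_t\,dt+\sum_iL_iV_t\,dB^i_t,\qquad V_0=\one .
\]
Then $W_t\xi=V_t\xi$ defines an unravelling on Wiener space. The sample paths of
the associated Markov process are known as \textbf{quantum trajectories}.
\end{example}

\begin{example}\label{exmeasure}
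A \textbf{continuous product of measure classes} is a family of measure spaces
$(\Omega_t,\mu_t)$ with associative identifications
$\Omega_{s+t}=\Omega_s\times\Omega_t$, under which $\mu_{s+t}$ is equivalent to
$\mu_s\times\mu_t$. With suitable measurability, the spaces $L^2(\mu_t)$ form a
product system, and the algebras $L^\infty(\mu_t)$ form a diagonal. Brownian
increments give Fock space in this way. Random sets and Gaussian processes give
Tsirelson's systems of types II and III (\cite{TsirelsonSets},
\cite{TsirelsonColoured}, \cite{TsirelsonSurvey}).
\end{example}

\begin{remark}
Both examples describe a quantum evolution by means of an ordinary stochastic
process. In the first the process records the state of the system, and in the
second it records the state of the environment. Our subject is whether such
descriptions always exist.
\end{remark}

\section{Survey of Earlier Results}

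Sauvageot \cite{Sauvageot} and Gaebler \cite{Gaebler} constructed noncommutative
Markov processes by imitating the Daniell--Kolmogorov construction, with a kind
of free product in place of the tensor product. Gaebler obtained in this way a
unital continuous dilation of every CP$_0$-semigroup on a separable
W$^*$-algebra. Bhat's theorem \cite{Bhat} attaches to every CP$_0$-semigroup on
$B(H)$ a minimal E$_0$-semigroup, and hence a product system; see
\cite{ArvesonBook} and \cite{ShalitSkeide} for this theory. These results apply
to all semigroups, but the processes they produce are noncommutative.

Classical processes have been obtained from formulas for the generator. Jump
processes go back to Davies \cite{Davies}, and diffusions to the work of Gisin,
Di\'osi, Belavkin, Barchielli and others; see \cite{BarchielliGregoratti},
\cite{GisinPercival}, and \cite{HolevoBook}. Holevo \cite{HolevoSDE} and Mora and
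Rebolledo \cite{MoraRebolledo} treat unbounded generators of Lindblad form. Not
every generator has that form \cite{SHW}. At the far extreme are the
E$_0$-semigroups of type III found by Powers \cite{Powers}, for which no
equation as in Example \ref{exlindblad} can hold (Remark \ref{remunit}). We know
of no earlier existence theorem for unravellings that is free of hypotheses on
the generator.

For product systems, Arveson \cite{ArvesonI} showed that those generated by
their units are Fock systems, which are classical. Liebscher \cite{Liebscher}
showed that a system with a unit is a direct integral over random closed sets,
with fibers that may have any dimension. Random sets have recently been studied
in connection with type III as well \cite{Floricel}. To our knowledge it has not
been decided whether every product system is classical, or even whether every
one is contained in a classical system.

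We prove three results.
\begin{enumerate}
\item Every CP$_0$-semigroup on $B(H)$ has an unravelling (Theorem
\ref{thmunravel}).
\item Every product system is a subsystem of a classical one (Theorem
\ref{thmembed}).
\item Some product system is not classical (Theorem \ref{thmnodiagonal}).
\end{enumerate}
By the first, the Daniell--Kolmogorov construction itself applies to every
quantum Markov semigroup on $B(H)$. The other two say that the environment can
always be measured completely and continuously, but not always by a
projection-valued measurement.

Several ingredients are borrowed. The kernels $P_W$ are familiar from
discrete-time quantum trajectories (\cite{KummererMaassen}, \cite{BFPP}). The
operators $W$ are strong random operators in the sense of Skorohod
\cite{Skorohod}, and convolution semigroups of instruments are discussed in
\cite{HolevoBook}. Our Gaussian instruments produce the ``Scrooge'' ensembles of
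\cite{JRW}. Obtaining continuous-time objects as limits in law of discrete ones
is a standard method for stochastic flows (\cite{LeJanRaimond},
\cite{TsirelsonSurvey}). The sources for the counterexample are given at the
start of Chapter \ref{chapcounter}.

\chapter{The Space of Instruments}\label{chapinstruments}

\section{Introduction}

In discrete time there is nothing to prove: one chooses an instrument for a
single channel and iterates it. We will let the time step go to zero. There are
two dangers. A limit of pure states may be mixed, and a limit of Markov
processes may fail to be Markov. The first is excluded because the barycenters
are prescribed, which forces tightness in the norm topology. The second is
excluded because the linearity of $W$ gives a Lipschitz bound which does not
grow under iteration.

\section{A Lipschitz Estimate and a Tightness Estimate}

For a function $f$ on $\PP$ let $\tilde f(x)=\|x\|^2f([x])$, with
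$\tilde f(0)=0$, and let
\[
L(f)=\sup_{x\ne y}\frac{|\tilde f(x)-\tilde f(y)|}{\|x-y\|\,(\|x\|+\|y\|)} .
\]
Note that $\widetilde{P_Wf}(x)=\int\tilde f(Wx)\,d\mu$ for every $x\in\XX$.

\begin{lemma}\label{lemlip}\
\begin{enumerate}
\item $L(f)$ is finite iff $f$ is Lipschitz. In that case $|f|\le L(f)$ and
$|f(p)-f(q)|\le2L(f)\dist(p,q)$.
\item For every instrument $W$ and Lipschitz $f$, we have $L(P_Wf)\le L(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}\
\begin{enumerate}
\item The two inequalities follow by taking $y=0$, and by taking $x$ and $y$ to
be unit vectors. Conversely, suppose $|f|\le M$ and $f$ has Lipschitz constant
$N$. If $\|x\|\ge\|y\|>0$ then $\dist([x],[y])\le2\|x-y\|/\|y\|$, and so
\[
|\tilde f(x)-\tilde f(y)|\le M(\|x\|^2-\|y\|^2)+2N\|y\|\,\|x-y\|
\le(M+N)\|x-y\|(\|x\|+\|y\|).
\]
\item Since $W$ is a linear isometry, the Cauchy--Schwarz inequality gives
\begin{align*}
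\big|\widetilde{P_Wf}(x)-\widetilde{P_Wf}(y)\big|
&\le L(f)\int\|W(x-y)\|\,(\|Wx\|+\|Wy\|)\,d\mu\\
&\le L(f)\,\|x-y\|\,(\|x\|+\|y\|). \qedhere
\end{align*}
\end{enumerate}
\end{proof}

\begin{lemma}\label{lemtight}
Let $\mathcal K$ be a norm-compact set of density operators on a Hilbert space
$K$. The probability measures on $\PP(K)$ with barycenter in $\mathcal K$ form a
tight and weakly compact set, on which the barycenter map is norm continuous.
\end{lemma}

\begin{proof}
Choose finite-rank projections $e_k$ with $\tr(\rho(\one-e_k))\le4^{-k}$ for all
$\rho\in\mathcal K$ and $k\ge1$. The set
\[
\Gamma_m=\{p:\ \tr(p(\one-e_k))\le m2^{-k}\text{ for all }k\ge1\}
\]
is closed and totally bounded, hence compact. If $\nu$ has barycenter in
$\mathcal K$, Markov's inequality shows that the complement of $\Gamma_m$ has
measure at most $\sum_k2^{-k}/m=1/m$. This is tightness.

The functions $p\mapsto\tr(pa)$ are bounded and continuous, so the barycenter
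map is continuous into the weak topology of the trace class. The set
$\mathcal K$ is closed in that topology, which agrees on $\mathcal K$ with the
norm topology. Prokhorov's theorem finishes the proof.
\end{proof}

\section{Kraus Measures and Limits}

We fix a unit vector $x_0\in\XX$ which has dense range as an operator
$\ell^2\to H$. The vectors $x_0b$, for $b\in B(\ell^2)$, are then dense in
$\XX$. We also fix a Borel map $p\mapsto\hat p$ choosing a unit vector in the
range of each $p\in\PP$.

\begin{definition}
A \textbf{Kraus measure} for a channel $\psi$ is a probability measure on $\PP$
with barycenter $\psi_*([x_0])$.
\end{definition}

By \eqref{eqbasic}, an instrument $W$ with channel $\psi$ has the Kraus measure
$\nu_W=P_W([x_0],\cdot)$. We now show that all Kraus measures arise in this way,
and that $\nu_W$ controls the whole kernel. We say that kernels $P_n$
\textbf{converge} to $P$, along a given filter, if $P_nf\to Pf$ uniformly on
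compact sets for every Lipschitz $f$.

\begin{proposition}\label{propkraus}\
\begin{enumerate}
\item Let $\nu$ be a Kraus measure for $\psi$. The formula
\[
W_\nu(x_0\eta)(p)=\hat p\,\eta,\qquad \eta\in\ell^2,
\]
defines an instrument $W_\nu$ on $(\PP,\nu)$, with channel $\psi$ and Kraus
measure $\nu$.
\item The kernel $P_W$ is determined by $\nu_W$. If $\nu_{W_n}\to\nu_W$ weakly
along a filter, then $P_{W_n}\to P_W$ along that filter.
\end{enumerate}
\end{proposition}

\begin{proof}\
\begin{enumerate}
\item Pair the barycenter with the positive operator $x\mapsto ax[\eta]$ on
$\XX$, where $a\ge0$ and $\eta\neq0$. This gives
\[
\int\la\hat p\eta,a\,\hat p\eta\ra\,d\nu(p)=\la x_0\eta,\psi(a)x_0\eta\ra .
\]
Taking $a=\one$ shows that $W_\nu$ is well defined and extends to an isometry on
$H$. The general case shows that its channel is $\psi$. Finally
$W_\nu x_0(p)=\hat p$, so its Kraus measure is $\nu$.
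\item Since $W(x_0b)=(Wx_0)b$, we have
\[
\widetilde{P_Wf}(x_0b)=\int_\PP\tilde f(\hat p\,b)\,d\nu_W(p).
\]
For Lipschitz $f$ the integrand is a bounded continuous function of $p$. Both
assertions therefore hold at the points $[x_0b]$. These points are dense, and
the functions $P_{W_n}f$ are uniformly Lipschitz by Lemma \ref{lemlip}.
\qedhere
\end{enumerate}
\end{proof}

\begin{proposition}\label{proplimit}
Let $\phi$ be a CP$_0$-semigroup and $\UU$ a free ultrafilter on $\mathbb N$.
Let $W_n$ and $W_n'$ be instruments with channels $\phi_{t_n}$ and
$\phi_{t_n'}$, where $t_n\to t$ and $t_n'\to t'$.
\begin{enumerate}
\item Along $\UU$, the kernels $P_{W_n}$ converge to the kernel of an instrument
with channel $\phi_t$.
\item If $t=0$, the limit is the identity.
\item $\lim_\UU P_{W_n}P_{W_n'}=(\lim_\UU P_{W_n})(\lim_\UU P_{W_n'})$.
\end{enumerate}
\end{proposition}

\begin{proof}\
\begin{enumerate}
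\item The barycenters $\phi_{t_n*}([x_0])$ converge in norm. By Lemma
\ref{lemtight}, the measures $\nu_{W_n}$ converge along $\UU$ to a Kraus measure
for $\phi_t$. Now apply Proposition \ref{propkraus}.
\item If $P$ is the limit, then $P(p,\cdot)$ has barycenter $p$. Hence
$\tr(qp)=1$ for $P(p,\cdot)$-almost every $q$, and $P(p,\cdot)$ is the point
mass at $p$.
\item Call the two limits $P$ and $P'$. Fix a Lipschitz $f$ and a point $p$, and
let $g_n=P_{W_n'}f$ and $g=P'f$. The $g_n$ are uniformly bounded and converge to
$g$ uniformly on compact sets. The measures $P_{W_n}(p,\cdot)$ have the
convergent barycenters $\phi_{t_n*}(p)$, so they are tight. Therefore
$P_{W_n}(g_n-g)(p)\to0$. Also $P_{W_n}g(p)\to Pg(p)$, because $g$ is Lipschitz.
This proves pointwise convergence, and Lemma \ref{lemlip} makes it uniform on
compact sets. \qedhere
\end{enumerate}
\end{proof}

\chapter{Construction of the Unravelling}\label{chapunravel}

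\section{Introduction: Choosing a Single Step}

Any instruments for the channels $\phi_{1/n}$ would lead to an unravelling. To
preserve symmetries we make a choice that does not favor one Kraus decomposition
over another.

\begin{definition}
Let $\psi(a)=\sum_iv_i^*av_i$ be a channel, and let $g_i$ be independent
standard complex Gaussian variables. The \textbf{Gaussian instrument} of $\psi$
is
\[
W\xi=\sum_ig_i\,v_i\xi .
\]
\end{definition}

The series converges in $L^2$, and orthonormality of the $g_i$ shows that $W$ is
an instrument with channel $\psi$. For a unit vector $x\in\XX$, the random
vector $Wx$ is a centered, circularly symmetric Gaussian with covariance
$\psi_*([x])$. Its law depends only on that covariance.

\section{The Unravelling Theorem}

A \textbf{symmetry} of $\phi$ is a unitary $u\in B(H)$ such that
$\phi_t(u^*au)=u^*\phi_t(a)u$ for all $a$ and $t$. We write $f^u(p)=f(upu^*)$.

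\begin{theorem}\label{thmunravel}
Every CP$_0$-semigroup $\phi$ on $B(H)$ has an unravelling. It can be chosen so
that $P_t(f^u)=(P_tf)^u$ for every symmetry $u$ of $\phi$.
\end{theorem}

\begin{proof}
Fix a free ultrafilter $\UU$ on $\mathbb N$, and let $G_n$ be the kernel of the
Gaussian instrument of $\phi_{1/n}$.
\begin{enumerate}
\item The power $G_n^{\lfloor nt\rfloor}$ is the kernel of an instrument with
channel $\phi_{\lfloor nt\rfloor/n}$. By Proposition \ref{proplimit},
\[
P_t=\lim_\UU G_n^{\lfloor nt\rfloor}
\]
is the kernel of an instrument $W_t$ with channel $\phi_t$, and $P_0$ is the
identity.

\item Write $\lfloor n(s+t)\rfloor=\lfloor ns\rfloor+\lfloor nt\rfloor
+\epsilon_n$ with $\epsilon_n\in\{0,1\}$. Then
\[
G_n^{\lfloor n(s+t)\rfloor}
=G_n^{\lfloor ns\rfloor}\,G_n^{\lfloor nt\rfloor}\,G_n^{\epsilon_n}.
\]
The last factor tends to the identity by part 2 of Proposition \ref{proplimit}.
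Part 3, applied twice, gives $P_{s+t}=P_sP_t$.

\item Let $t_k\to t$ and put $m_k=\min(t_k,t)$. Along any free ultrafilter,
$P_{m_k}$ has a limit $Q$. The identities
\[
P_t=P_{m_k}P_{t-m_k},\qquad P_{t_k}=P_{m_k}P_{t_k-m_k}
\]
and Proposition \ref{proplimit} show that $P_t=Q$ and that $P_{t_k}\to Q$. Since
the ultrafilter was arbitrary, $P_{t_k}\to P_t$. Together with Lemma
\ref{lemlip}, this makes $(t,p)\mapsto P_tf(p)$ continuous for Lipschitz $f$,
which is condition 3 of Definition \ref{defunravel}.

\item Let $u$ be a symmetry and $W$ the Gaussian instrument of $\phi_{1/n}$. The
Gaussian vectors $W(ux)$ and $uWx$ have the same covariance, hence the same law.
Thus $G_n(f^u)=(G_nf)^u$, and this identity passes to powers and to limits.
\qedhere
\end{enumerate}
\end{proof}

\section{The Trajectories}

\begin{corollary}\label{corprocess}
Let $\phi$ be a CP$_0$-semigroup on $B(H)$ and $\rho$ a density operator. There
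is a time-homogeneous Markov process $\{p_t\}_{t\ge0}$ in $\PP(H)$, continuous in
probability, with $\EE\,p_0=\rho$ and
\[
\EE\big[\tr(p_{s+t}\,a)\,\big|\,p_r,\ r\le s\big]=\tr(p_s\,\phi_t(a)),
\qquad a\in B(H).
\]
If $\rho$ is invariant, the process can be chosen stationary.
\end{corollary}

\begin{proof}
The spectral decomposition of $\rho$ gives an initial law with barycenter
$\rho$. Apply the Daniell--Kolmogorov construction to the kernels $P_t$ on the
Polish space $\PP(H)$. The displayed identity is \eqref{eqbasic}.

For $s$ in a bounded interval the laws of $p_s$ are tight by Lemma
\ref{lemtight}. Also $\phi_{t*}\to\id$ uniformly on compact sets as $t\to0$.
Hence $\EE\tr(p_sp_{s+t})=\EE\tr(p_s\phi_{t*}(p_s))\to1$ uniformly in such $s$,
which is continuity in probability.

If $\rho$ is invariant, the commuting continuous affine maps $\nu\mapsto\nu P_t$
preserve the compact convex set of laws with barycenter $\rho$. The
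Markov--Kakutani theorem provides a common fixed point.
\end{proof}

\begin{remark}
Put $\check a(p)=\tr(pa)$. Then $a\mapsto\check a$ is a unital order embedding of
$B(H)$ into $C_b(\PP(H))$, and $P_t\check a=(\phi_t(a))^\vee$. So every
CP$_0$-semigroup on $B(H)$ is the restriction of a classical Markov semigroup to
an invariant space of functions.
\end{remark}

\begin{remark}\label{remunit}
In Example \ref{exlindblad} more is true: $W_{s+t}$ and $W_s*W_t$ have the same
law as random operators, with no rescaling, and $W_t\xi\to\xi$ in mean square as
$t\to0$. This cannot be required in general. It would make
$c_t\xi=\int W_t\xi\,d\mu$ a strongly continuous semigroup of contractions. For
an E$_0$-semigroup $\alpha$ we would have $c_t\alpha_t(a)=ac_t$, by
\eqref{eqintertwine} below, so that $\{c_t^*\}$ would be a unit. Thus in type
III the freedom to rescale is essential.
\end{remark}

\chapter{Embedding Product Systems}\label{chapembed}

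\section{Introduction}

For an E$_0$-semigroup one has $H\simeq E_t\otimes H$, and the channel
$\alpha_t$ discards the factor $E_t$. An instrument with this channel is
therefore a measurement on $E_t$, and it embeds $E_t$ in a space of functions of
the outcome. We show that the spaces of functions supplied by an unravelling
themselves form a product system.

We need one more piece of notation. Let $W$ be an instrument on $(\Omega,\mu)$
with Kraus measure $\nu$. Write
\[
Wx_0(\omega)=\lambda(\omega)\,\widehat{\theta(\omega)},
\]
where $\lambda$ is scalar and $\theta=[Wx_0]$ (a fixed point of $\PP$ where
$Wx_0=0$). By definition $\theta$ carries $|\lambda|^2\mu$ to $\nu$. Hence the
\textbf{weighted composition operator}
\begin{equation}\label{eqR}
R_W:L^2(\nu)\to L^2(\mu),\qquad R_Wg=\lambda\cdot(g\circ\theta),
\end{equation}
is an isometry. Evaluation on the vectors $x_0\eta$ shows that
$(R_W\otimes\one)W_\nu=W$.

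\section{The Embedding Theorem}

\begin{theorem}\label{thmembed}
For every product system $E$ there are a classical product system $F$ and a
Borel family of isometries $J_t:E_t\to F_t$ with $J_{s+t}(ST)=J_s(S)J_t(T)$.
\end{theorem}

\begin{proof}
A one-dimensional system is classical, so suppose $\dim E_t=\infty$. By
Arveson's theorem we may take $E$ to be the product system of an
E$_0$-semigroup $\alpha$ on $B(H)$. Let $\{P_t\}$ be the kernels of an
unravelling of $\alpha$, and set
\[
\nu_t=P_t([x_0],\cdot),\qquad W_t=W_{\nu_t},\qquad F_t=L^2(\PP,\nu_t).
\]
By Proposition \ref{propkraus}, $W_t$ has kernel $P_t$. So $W_s*W_t$ has Kraus
measure $\nu_{s+t}$, and \eqref{eqR} gives an isometry
\[
R_{s,t}=R_{W_s*W_t}:F_{s+t}\to F_s\otimes F_t .
\]
We proceed in steps.
\begin{enumerate}
\item \emph{The embeddings.} Since $\alpha_t$ is multiplicative, expanding
$\|(\one\otimes a)W_t\xi-W_t\alpha_t(a)\xi\|^2$ gives zero. That is,
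\begin{equation}\label{eqintertwine}
W_t\,\alpha_t(a)=(\one\otimes a)W_t .
\end{equation}
For $T\in E_t$ the operator $W_tT$ therefore intertwines $a$ with
$\one\otimes a$. So $W_tT\xi=J_t(T)\otimes\xi$ for a unique $J_t(T)\in F_t$, and
$J_t$ is a linear isometry. For $S\in E_s$ and $T\in E_t$ we have
$(W_s*W_t)ST\xi=J_s(S)\otimes J_t(T)\otimes\xi$, whence
\begin{equation}\label{eqJ}
R_{s,t}J_{s+t}(ST)=J_s(S)\otimes J_t(T).
\end{equation}

\item \emph{The functions $J_t(T)$ separate points projectively.} Choose an
orthonormal basis $\{T_i\}$ of $E_t$ and Borel representatives of the $J_t(T_i)$,
and let $j_t(p)$ be the sequence $(J_t(T_i)(p))_i$. Since $\sum_iT_iT_i^*=\one$,
\[
W_tx_0=\sum_iJ_t(T_i)\otimes T_i^*x_0\qquad\text{in }L^2(\nu_t;\XX).
\]
A subsequence of the partial sums converges almost everywhere. So for $p$ in a
conull Borel set,
\[
\hat p=\lim_{m\to\infty}\sum_{i\le n_m}J_t(T_i)(p)\,T_i^*x_0 .
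\]
On this set $j_t(p)\neq0$, and if $j_t(p)$ and $j_t(q)$ are proportional then
$p=q$.

\item \emph{$R_{s,t}$ is unitary.} Let $\lambda$ and $\theta$ be as in
\eqref{eqR}, and let $\{S_i\}$ and $\{T_k\}$ be the chosen bases of $E_s$ and
$E_t$. By \eqref{eqJ}, for almost every $(p,q)$ and all $i,k$,
\[
\lambda(p,q)\,J_{s+t}(S_iT_k)(\theta(p,q))=J_s(S_i)(p)\,J_t(T_k)(q).
\]
By step 2 the right side is nonzero for some $i,k$, so $\lambda\ne0$ almost
everywhere. Moreover, $\theta(p,q)$ determines $j_s(p)\otimes j_t(q)$ up to a
scalar, and hence determines $p$ and $q$. Thus $\theta$ is injective on a conull
Borel set, and has a Borel inverse there. It follows that $R_{s,t}$ is onto, and
that it carries $L^\infty(\nu_{s+t})$ onto
$L^\infty(\nu_s)\vntimes L^\infty(\nu_t)$. We define the product on $F$ by
$fg=R_{s,t}^*(f\otimes g)$.

\item \emph{Associativity.} The operators $(R_{r,s}\otimes\one)R_{r+s,t}$ and
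$(\one\otimes R_{s,t})R_{r,s+t}$ have the form
$g\mapsto\lambda_m\cdot(g\circ\theta_m)$, for $m=1,2$. Here $\lambda_m$ is
almost everywhere nonzero and $\theta_m$ preserves the measure class. By
\eqref{eqJ} the two operators agree on $J_{r+s+t}(E_{r+s+t})$, so
\[
\lambda_1\cdot(j_{r+s+t}\circ\theta_1)=\lambda_2\cdot(j_{r+s+t}\circ\theta_2)
\]
almost everywhere. Step 2 gives $\theta_1=\theta_2$, and then
$\lambda_1=\lambda_2$.

\item \emph{Measurability of the product.} The map $t\mapsto\nu_t$ is weakly
continuous. Hence $\{F_t\}$ is a Borel field, generated by the constant sections
given by bounded Borel functions on $\PP$. Its fibers are infinite-dimensional
by step 1.

Choose countably valued Borel maps $b_m:\PP\to B(\ell^2)$ with
$\|x_0b_m(p)-\hat p\|\le2^{-m}$. Let
\[
z(p,q)=\lim_{m\to\infty}\hat q\,b_m(p)
\]
where the limit exists in $\XX$, and $z(p,q)=0$ elsewhere. For fixed $t$ and $p$,
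the functions $q\mapsto\hat q\,b_m(p)$ are equal to $W_t(x_0b_m(p))$. They
converge to $W_t\hat p$ geometrically fast in $L^2(\nu_t;\XX)$, and so almost
everywhere. Thus the single Borel function $z$ represents $(W_s*W_t)x_0$ for all
$s$ and $t$, and $\lambda,\theta$ can be taken independent of $s$ and $t$. For
bounded Borel $f,g,h$, it follows that
\[
\la fg,h\ra=\iint\overline{f(p)g(q)}\,\lambda(p,q)\,h(\theta(p,q))\,
d\nu_s(p)\,d\nu_t(q)
\]
is a Borel function of $(s,t)$.

\item \emph{Measurability of $J$.} Fix a bounded Borel $f$ and a unit vector
$\xi\in H$. The expression $\la f\otimes\xi,W_t\zeta\ra$ is continuous in
$\zeta$. For $\zeta=x_0\eta$ it equals
$\int\overline{f(p)}\la\xi,\hat p\eta\ra\,d\nu_t(p)$, which is Borel in $t$. So it
is jointly Borel. Hence $\la f,J_t(T)\ra=\la f\otimes\xi,W_tT\xi\ra$ is Borel in
$(t,T)$.
\end{enumerate}
Thus $F$ is a product system with diagonal $\{L^\infty(\nu_t)\}$, and $J$ is
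multiplicative by \eqref{eqJ}.
\end{proof}

\begin{remark}
The weight $\lambda$ is complex. So $F$ has the form described in Example
\ref{exmeasure}, except that its multiplication may be twisted by a phase. We do
not claim that the phase can be removed.
\end{remark}

\chapter{A Product System with No Diagonal}\label{chapcounter}

\section{Introduction}

The example is a bundle of Hilbert spaces over the zero sets of Brownian motion.
The underlying measure class is Tsirelson's \cite{TsirelsonSets}, and bundles
over random sets are studied in \cite{Liebscher}. At each point where the zero
set resumes after a gap we place a three-dimensional Hilbert space, somewhat as
signs are placed at local minima in Warren's noise of splitting \cite{Warren}.
This space is defined through a divergent product of random unitary matrices. As
in Tsirelson's equation \cite{TsirelsonSDE}, no coordinates in it can be
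computed from the nearby part of the set.

We use this twice. First, the space has no locally defined conjugation, and this
forces any diagonal to contain all functions of the random set. Second, it has
no locally defined basis, and this prevents those functions from being extended
to a diagonal.

\section{Construction of the System}

Let $Z$ be the zero set of a Brownian motion started at $1$. Write
$Z_t=Z\cap[0,t]$, and let $\mu_t$ be the law of $Z_t$. A \textbf{gap} of a closed
set is a bounded component of its complement in $\mathbb R$. We use two standard
facts.
\begin{enumerate}
\item[(Z1)] Each fixed time lies outside $Z$ almost surely, and
$\mu_t(\{\emptyset\})>0$. The concatenation $Y\vee Y'=Y\cup(Y'+s)$ carries
$\mu_s\times\mu_t$ to a measure equivalent to $\mu_{s+t}$ (\cite{TsirelsonSets}).
\item[(Z2)] Let $d$ be the first zero after a fixed time. The lengths of the gaps
after $d$, indexed by local time, form a Poisson point process independent of
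$d$. Its characteristic measure is a multiple of $\ell^{-3/2}\,d\ell$, and
together with $d$ it determines $Z\cap[d,\infty)$ (\cite{RevuzYor}, Chapter XII).
\end{enumerate}

\begin{definition}
Let $Y\subset(0,\infty)$ be closed in $\mathbb R$.
\begin{enumerate}
\item A \textbf{site} of $Y$ is a point $d\in Y$ which is the right endpoint of a
component of $(0,\infty)\setminus Y$. We write $w(d)$ for the length of that
component. In particular, $\min Y$ is a site if $Y\neq\emptyset$.
\item For $k\ge1$, a gap has \textbf{class} $k$ if its length lies in
$I_k=(2^{-k},2^{1-k}]$.
\item $Y$ is \textbf{regular} if, for every site $d$ and every $w>0$, the interval
$[d,d+w]$ contains gaps of all sufficiently large classes.
\end{enumerate}
\end{definition}

The sets $Z$ and $Z_t$ are almost surely regular. Indeed, every site is the first
zero after some rational time. By (Z2), the local time from such a site to the
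next gap of class $k$ is exponential, with mean proportional to $2^{-k/2}$. These
means are summable, so the local times tend to zero almost surely, and the gaps
in question shrink to the site.

Let $G=SU(3)$. Choose a Borel map $\gamma:(0,1]\to G$ which, for each $k$, carries
the normalized restriction of $\ell^{-3/2}d\ell$ to $I_k$ onto Haar measure. Let
$d$ be a site of a regular set $Y$, and let $0<w\le\infty$. Define
$\gamma_k(d,w)=\gamma(\ell)$, where $\ell$ is the length of the first gap of class
$k$ contained in $[d,d+w]$. If there is no such gap, let $\gamma_k(d,w)=\one$. By
regularity, changing $w$ changes only finitely many of the $\gamma_k(d,w)$.

\begin{definition}
The space $V_d$ consists of the sequences $(v_k)$ in $\C^3$ such that
$v_k=\gamma_k(d,w)v_{k-1}$ for all large $k$. Two sequences are identified if they
eventually agree, and the norm is $\lim_k\|v_k\|$. For each $w$, the
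\textbf{frame} of width $w$ is the unitary
\[
\C^3\to V_d,\qquad v\mapsto\big(\gamma_k(d,w)\cdots\gamma_1(d,w)\,v\big)_k .
\]
The \textbf{reference vector} $e_d\in V_d$ is the image of $(1,0,0)$ under the frame
of width $w(d)$.
\end{definition}

The space $V_d$ depends only on the germ of $Y-d$ at $0$. Any two frames differ by
an element of $G$. For regular $Y$ we form the infinite tensor product over its
sites,
\[
H_Y=\bigotimes_d\,(V_d,e_d),\qquad H_\emptyset=\C .
\]
An \textbf{elementary vector} is a product vector whose factors equal $e_d$ at all
but finitely many sites. These vectors are total in $H_Y$.

\begin{proposition}
The spaces $E_t=\int^\oplus H_Y\,d\mu_t(Y)$ form a product system.
\end{proposition}

\begin{proof}
Let $Y\subset(0,s)$ and $Y'\subset(0,t)$ be compact and regular. The sites of
$Y\vee Y'$ are those of $Y$ and those of $Y'+s$, and the spaces $V_d$ are
unchanged. A reference vector can change only at $\min Y'+s$, or at a site $d$ of
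$Y$ with $d+w(d)>s$. In the latter case $w(d)>s-\max Y>0$, so there are only
finitely many such sites. We therefore have canonical identifications
$H_{Y\vee Y'}=H_Y\otimes H_{Y'}$, and they are associative.

Let $\Delta_{s,t}$ be the density of the image of $\mu_s\times\mu_t$ with respect to
$\mu_{s+t}$, and define
\[
(xy)(Y\vee Y')=\Delta_{s,t}(Y\vee Y')^{1/2}\;x(Y)\otimes y(Y').
\]
By (Z1) this gives a unitary $E_s\otimes E_t\to E_{s+t}$. It is associative by the
chain rule for densities.

For the Borel structure, list the sites of a nonempty $Y$ by decreasing $w(d)$,
breaking ties by position, and use the frames of width $w(d)$. This identifies
$H_Y$ with a fixed infinite tensor power of $\C^3$. In these coordinates the
identifications above consist of a rearrangement of the factors and finitely many
elements of $G$, all of which are Borel in $(s,Y,Y')$. The family $\mu_t$ is Borel
in $t$, so $\Delta_{s,t}$ can be chosen jointly Borel. Hence the multiplication is
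Borel.
\end{proof}

\section{What Can Be Computed from a Germ}

From now on $d=\min Z$. The group $G$ acts by conjugation on the linear maps of
$\C^3$, and also on the antilinear maps. Since frames differ by elements of $G$, it
makes sense to call a space of linear or antilinear maps of $V_d$
\textbf{invariant}.

\begin{lemma}\label{lemgerm}
For $Z$ in a set of full measure, let $S(Z)$ be a complex vector space of linear
maps of $V_d$, depending measurably on $Z$. Suppose that $S(Z)=S(Z')$ whenever $Z$
and $Z'$ belong to this set and agree on a neighborhood of $[0,d]$. Then $S(Z)$ is
almost surely invariant. The same holds for spaces of antilinear maps.
\end{lemma}

\begin{proof}
Let $\ell_k$ be the length of the first gap of class $k$. By (Z2), $Z$ is a
function of independent variables $\chi,\ell_1,\ell_2,\dots$. Here $\chi$ records
$d$, the local times of these gaps, and all the other gaps with their local times.
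Each $\gamma_k=\gamma(\ell_k)$ is Haar distributed. Let $s(Z)$ be $S(Z)$ read in the
frame of width $\infty$. It takes values in a finite union of Grassmannians, on
which we fix a compatible metric $\delta$.

Obtain $Z^k$ from $Z$ by replacing $\ell_k$ with an independent copy $\ell_k'$, and
let $\gamma_k'=\gamma(\ell_k')$. Then $Z^k$ has the same law as $Z$ and agrees with it
on a neighborhood of $[0,d]$. So the two sets have the same $V_d$ and, almost surely,
the same $S$. Comparing their frames gives
\[
s(Z^k)=g_k\,s(Z)\,g_k^{-1},\qquad
g_k=(\gamma_k'\gamma_{k-1}\cdots\gamma_1)^{-1}\,\gamma_k\gamma_{k-1}\cdots\gamma_1 .
\]
Conditionally on $\chi$ and all the $\ell_j$, the element $g_k$ is Haar distributed.
Therefore
\[
\EE\,\delta\big(s(Z^k),s(Z)\big)=\EE\int_G\delta\big(g\,s(Z)g^{-1},s(Z)\big)\,dg .
\]
The right side does not depend on $k$. The left side tends to zero as $k\to\infty$,
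because $s(Z)$ is a limit in probability of functions of $\chi,\ell_1,\dots,\ell_m$,
and such a function is unaffected when $k>m$. Hence both sides vanish.
\end{proof}

\begin{remark}\label{remreps}
We will combine the lemma with two facts about $G$.
\begin{enumerate}
\item There is no invariant line of antilinear maps. The group $G$ has no nontrivial
character, so it would fix such a line pointwise. But the central element
$e^{2\pi i/3}\one$ multiplies every antilinear map by $e^{4\pi i/3}$.
\item An invariant space of mutually commuting linear maps consists of scalars. This
is because $M_3(\C)$ is the direct sum of the inequivalent irreducible
representations $\C\one$ and $\mathfrak{sl}_3$.
\end{enumerate}
\end{remark}

To extract operators on $V_d$ we use slices. For $t>d$ write
$H_{Z_t}=V_d\otimes K_t$, where $K_t$ is the tensor product over the other sites. If
$T$ is a bounded linear or antilinear operator on $H_{Z_t}$ and $\eta,\zeta\in K_t$,
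the \textbf{slice} $T_{\eta,\zeta}$ is the map of $V_d$ defined by
\[
\la v,T_{\eta,\zeta}v'\ra=\la v\otimes\eta,\,T(v'\otimes\zeta)\ra .
\]
We write $\Sl(\mathcal T)$ for the span of the slices of the operators in a set
$\mathcal T$. As $V_d$ is finite-dimensional, it suffices to use elementary $\eta$
and $\zeta$.

For $d<r<t$ with $r\notin Z$, let $Z_{r,t}=(Z\cap[r,t])-r$, so that
$K_t=K_r\otimes H_{Z_{r,t}}$. An elementary vector of $K_t$ differs from the
reference vectors at only finitely many sites, all strictly to the right of $d$. So
for $r$ close enough to $d$ it has the form
\begin{equation}\label{eqelementary}
\eta=\varepsilon_r\otimes\eta_r,\qquad\eta_r\in H_{Z_{r,t}},
\end{equation}
where $\varepsilon_r\in K_r$ is the product of the reference vectors of $Z_t$ at the
sites in $(d,r)$. The unit vector $\varepsilon_r$ does not depend on $\eta$.

\section{The Nonexistence Theorem}

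\begin{theorem}\label{thmnodiagonal}
The product system $E$ is not classical. In particular, it is not isomorphic to the
product system of any continuous product of measure classes.
\end{theorem}

\begin{proof}
Suppose $\{\DD_t\}$ is a diagonal. All times $r,s,t$ below are rational, so that only
countably many null sets have to be discarded.
\begin{enumerate}
\item The normalized indicators $u_t$ of the event $\{Y=\emptyset\}$ satisfy
$u_su_t=u_{s+t}$. For $0\le r<s\le t$ consider the projection
\[
q_{r,s}=\one\otimes[u_{s-r}]\otimes\one\qquad\text{on }
E_t=E_r\otimes E_{s-r}\otimes E_{t-s},
\]
omitting factors of length zero. It is multiplication by the indicator of
$\{Y\cap[r,s]=\emptyset\}$. These projections generate $L^\infty(\mu_t)$.

\item Define an antilinear partial isometry $C_t$ on $E_t$ by
\[
C_t(au_t)=a^*u_t\quad(a\in\DD_t),\qquad C_t=0\text{ on }(\DD_tu_t)^\perp .
\]
This is well defined because $\DD_t$ is abelian. We have $C_{s+t}=C_s\otimes C_t$.
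Also $C_tu_t=u_t$ and $\la u_t,C_tx\ra=\overline{\la u_t,x\ra}$, so $C_t$ commutes with
$[u_t]$. Hence $C_t$ commutes with every $q_{r,s}$, and it decomposes into antilinear
operators $C_t(Y)$ on the fibers. The densities $\Delta_{s,t}$ are real, so almost
surely
\begin{equation}\label{eqC}
C_t(Z_t)=C_r(Z_r)\otimes C_{t-r}(Z_{r,t}),\qquad r<t .
\end{equation}

\item We claim that almost surely $C_t(Z_t)=0$ whenever $t>d$. By \eqref{eqC}, the
spaces $\Sl(C_t(Z_t))$ increase as $t$ decreases to $d$. Their union $S(Z)$ therefore
depends only on the germ of $Z$ at $d$, and it is invariant by Lemma \ref{lemgerm}.

On the other hand, take finitely many pairs of elementary vectors $\eta,\zeta\in K_t$.
For $r$ close to $d$, \eqref{eqelementary} and \eqref{eqC} give
\[
C_t(Z_t)_{\eta,\zeta}
=\la\eta_r,C_{t-r}(Z_{r,t})\zeta_r\ra\;C_r(Z_r)_{\varepsilon_r,\varepsilon_r}.
\]
So all these slices are multiples of one operator, and $\dim S(Z)\le1$. By Remark
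\ref{remreps}, $S(Z)=0$. An operator whose slices all vanish is zero, which proves
the claim.

\item By step 3 the initial space of $C_t$ is $\C u_t$, that is, $\DD_tu_t=\C u_t$.
Thus $[u_t]$ commutes with $\DD_t$, and belongs to it by maximality. Step 1 now gives
$L^\infty(\mu_t)\subset\DD_t$. It follows that $\DD_t$ is a direct integral of
algebras $\DD_t(Y)$, almost all of them maximal abelian in $B(H_Y)$. By uniqueness of
the decomposition, almost surely
\begin{equation}\label{eqD}
\DD_t(Z_t)=\DD_r(Z_r)\vntimes\DD_{t-r}(Z_{r,t}),\qquad r<t .
\end{equation}

\item By \eqref{eqD}, the space $S'(Z)=\Sl(\DD_t(Z_t))$ is the same for all $t>d$. So
it too depends only on the germ of $Z$ at $d$, and it is invariant by Lemma
\ref{lemgerm}.

\item We claim that $S'(Z)\otimes\one\subset\DD_t(Z_t)$. Let $a\in\DD_t(Z_t)$ and let
$\eta,\zeta\in K_t$ be elementary. For $r$ close to $d$, define an operator $a_r$ on
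$H_{Z_r}$ by
\[
\la y,a_ry'\ra=\la y\otimes\eta_r,\,a(y'\otimes\zeta_r)\ra .
\]
By \eqref{eqD} we have $a_r\in\DD_r(Z_r)$, and hence $a_r\otimes\one\in\DD_t(Z_t)$.
Also $\|a_r\|\le\|a\|\,\|\eta\|\,\|\zeta\|$. Let $v,v'\in V_d$, and let
$\eta',\zeta'\in K_t$ be elementary. For $r$ close enough to $d$,
\eqref{eqelementary} gives
\begin{align*}
\la v\otimes\eta',(a_r\otimes\one)(v'\otimes\zeta')\ra
&=\la v\otimes\varepsilon_r,\,a_r(v'\otimes\varepsilon_r)\ra\,\la\eta_r',\zeta_r'\ra\\
&=\la v,a_{\eta,\zeta}v'\ra\,\la\eta',\zeta'\ra .
\end{align*}
Thus $a_r\otimes\one$ converges weakly to $a_{\eta,\zeta}\otimes\one$ as $r$ decreases
to $d$, which proves the claim.

\item By step 6 the elements of $S'(Z)$ commute with one another. By step 5 and Remark
\ref{remreps}, they are scalars. So every slice of every element of $\DD_t(Z_t)$ is
scalar, which means that $\DD_t(Z_t)\subset\one\otimes B(K_t)$. Then the
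noncommutative algebra $B(V_d)\otimes\one$ commutes with $\DD_t(Z_t)$. This
contradicts maximality on the event $\{d<t\}$, which has positive probability.
\qedhere
\end{enumerate}
\end{proof}

\section{Diagonals in Type III?}

The proof of Theorem \ref{thmnodiagonal} depends on the unit $u$. We do not know
whether some system of type III fails to be classical, and in particular whether the
examples of Powers have diagonals. By Theorem \ref{thmembed}, they are at least
contained in systems that do.

We also have not determined when the limit in Theorem \ref{thmunravel} is independent
of the ultrafilter. Finally, Lemma \ref{lemtight} relies on the trace class, and our
argument does not decide whether Markov semigroups on general C$^*$-algebras have
pure-state trajectories.

\end{document}
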